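# Linear Sections of Lagrangian Grassmannians and Stable Rationality

Claude

*Autonomous unpublished manuscript*

Let $M$ be a complex rational homogeneous variety of Picard number one, embedded by the ample generator of its Picard group, and let $X$ be the intersection of $M$ with $c$ general hyperplanes.

We ask for which values of $c$ the variety $X$ is still rational, or at least stably rational.

The question is interesting only as long as $X$ is a Fano manifold, and in this range it goes back to Fano [Fa]. He showed that for $M=Gr(2,6)$ and $c=5$ one gets a threefold birational to a cubic. This threefold is irrational by Clemens and Griffiths [C-G], and the very general one is not stably rational by the recent work of Engel, de Gaay Fortman and Schreieder [E-G-S]. The Fano threefolds of genus 7, 9 and 10 are also linear sections (see [Mu]), but they are rational, and so are their higher dimensional analogues (see [K-P]).

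For $M=Gr(k,m)$ the Plücker coordinates are affine linear in each row of a matrix chart, so $X$ is rational for $c\le m-k$. For Grassmannians of lines we refer to [B-C-V]. Hypersurfaces of sufficiently large degree in Grassmannians were shown not to be stably rational by Lange and Zhang [L-Z]. But as far as we know, Fano's threefold has been the only Fano *linear* section for which stable rationality was disproved.

Here we treat the Lagrangian Grassmannians $LG(n,2n)$, whose linear sections are Fano for $c\le n$. A hyperplane section is rational. We prove in theorem (4.1) that, for $n\ge 8$, rationality is lost almost at once:

*a very general linear section of positive dimension is not stably rational, nor even retract rational, if $c\ge3$, or if $c=2$ and $n$ is even.*

This settles the question for all even $n\ge8$. For odd $n\ge9$ it leaves exactly one value, $c=2$, which we cannot decide. In section 5 we add two smaller cases, one of them a Fano sixfold in $LG(4,8)$.

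The framework is the degeneration method of Voisin [Vo] and Colliot-Thélène and Pirutka [C-P], in the form for open varieties due to Lange and Schreieder [L-S]. The obstruction is an unramified class coming from a Pfister form, as in [C-O]. The idea of showing that such a class vanishes on the whole boundary, instead of resolving singularities, is Schreieder's [Sc1].

The new ingredient is the choice of the degeneration, which exploits a group action. One hyperplane cuts out the symmetric space $SL(m)/SO(m)$, which carries a Stiefel-Whitney class. A second one is built from a stable vector in a representation of $SL(m)$. The Hilbert-Mumford criterion then forces the class to vanish at infinity.

## 1. Notation and preliminaries.

Varieties are irreducible and reduced. They are complex unless we say otherwise, and all fields contain $\mathbf C$. We put $[m]=\{1,\dots,m\}$.

The variety $LG=LG(n,2n)$ has dimension $n(n+1)/2$ and canonical bundle $\mathcal O(-n-1)$. The graphs of the symmetric $n\times n$ matrices $T$ form an open affine space $\mathbf A\subset LG$. On $\mathbf A$ the sections of $\mathcal O(1)$ are the linear combinations of the minors of $T$ of all sizes, the empty minor $1$ included.

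**Definition (1.1).** Fix a basis of $H^0(LG,\mathcal O(1))$ made of minors. A linear section of codimension $c$ is *very general* if it is defined by $c$ equations whose coefficients are algebraically independent over $\mathbf Q$.

By Bertini's theorem, such a section of positive dimension is a smooth variety which meets $\mathbf A$.

We will use the Puiseux field $\Omega=\bigcup_e\mathbf C((s^{1/e}))$. It is algebraically closed and has the cardinality of $\mathbf C$. So there are field isomorphisms $\mathbf C\simeq\Omega$. One can be chosen to match any two finite families of the same length which are algebraically independent over $\mathbf Q$.

**Definition (1.2).** Let $W$ be a variety over an algebraically closed field, $K$ its function field and $\delta_W\in CH_0(W_K)$ the class of the generic point. We say that $W$ has *property (D)* if $\delta_W$ is congruent modulo $2$ to a class coming from $CH_0(W)$.

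**Remark (1.3).** Property (D) passes to dense open subsets and is preserved by isomorphisms of the ground field. A smooth projective variety has it if it is retract rational, in particular if it is stably rational. It also has it if it is dominated by a projective space through a generically finite rational map of odd degree (see [Sc2] and the introduction of [L-S]).

The next lemma is a variant of a result in section 3 of [L-S]. No properness is required.

**Lemma (1.4).** *Let $\mathcal W$ be a smooth separated scheme of finite type over $\mathbf C[[s]]$ whose special fiber $Z$ and geometric generic fiber $\mathcal W_\Omega$ are varieties. If $\mathcal W_\Omega$ has property (D), then so does $Z$.*

**Proof.** After extracting a root of $s$, we may assume that $\delta\equiv z$ modulo $2$ on the generic fiber $W$, for some $z\in CH_0(W)$. The local ring $R$ of $\mathcal W$ at the generic point of $Z$ is a discrete valuation ring with uniformizer $s$. Its fraction field $K$ is the function field of $W$, and its residue field is $\mathbf C(Z)$.

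Consider Fulton's specialization map $CH_0(W_K)\to CH_0(Z_{\mathbf C(Z)})$ for the scheme $\mathcal W_R$ ([Fu], 20.3). It sends $\delta_W$ to $\delta_Z$. It sends $z_K$ to the base change of the specialization of $z$, which lies in $CH_0(Z)$. This proves the lemma.

We write $H^d(\cdot)$ for étale cohomology with coefficients $\mathbf Z/2$, and $(x)\in H^1$ for the class of a unit $x$. Since $-1$ is a square, $(x)(x)=0$. We will use four standard facts.

**H1)** If the Pfister form $\langle1,y_1\rangle\otimes\dots\otimes\langle1,y_d\rangle$ is isotropic over a field, then $(y_1)\cdots(y_d)=0$ (see [E-L]).

**H2)** For a field $L$, the group $H^d(L[[t]])=H^d(L)$ injects into $H^d(L((t)))$. The residue at a discrete valuation factors through the completion. Taking successive residues shows that $(f_1(y_1))\cdots(f_d(y_d))\ne0$ in $H^d(\mathbf C(y_1,\dots,y_d))$ whenever each polynomial $f_i$ has a simple root (see [CT]).

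**H3)** Let $R$ be a local ring of a smooth variety with function field $K$. Then $H^d(R)\to H^d(K)$ is injective, and its image consists of the classes with zero residue at all height one primes of $R$ (see [B-O], [CT]).

**H4)** Let $Y$ be smooth and projective, and let $\alpha\in H^d(\mathbf C(Y))$ have zero residue along every prime divisor. By H3), $\alpha$ has a value $\alpha(y)\in H^d(L)$ at every point $y\in Y(L)$. For every field $K$, the rule $y\mapsto\mathrm{cores}_{K(y)/K}\,\alpha(y)$ on closed points defines a homomorphism $CH_0(Y_K)\to H^d(K)$ (see [Me], [Sc2]).

**Definition (1.5).** From now on $m\ge4$ is an *even* integer, $d=m-2$ and $E=\mathbf C^m$. We let $\Sigma\simeq SL(m)/SO(m)$ be the variety of symmetric $m\times m$ matrices $S$ with $\det S=1$. For a field $F$ and $S\in\Sigma(F)$ we put
$$\alpha(S)=w_d(S)\in H^d(F).$$
This is the $d$-th Stiefel-Whitney class, that is, the $d$-th elementary symmetric function of $(x_1),\dots,(x_m)$ for a diagonalization $\langle x_1,\dots,x_m\rangle$ of $S$. It does not depend on the diagonalization (see [G-M-S]).

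**Lemma (1.6).** *If $S\simeq\langle x_1,\dots,x_m\rangle$, then $\alpha(S)=(x_1x_2)(x_1x_3)\cdots(x_1x_{m-1})$.*

**Proof.** Let $\sigma_j$ be the elementary symmetric functions of $(x_1),\dots,(x_{m-1})$. Since $\det S=1$ we have $(x_m)=\sigma_1$. Since $d$ is even,
$$\alpha(S)=\sigma_d+\sigma_1\sigma_{d-1}=(1+d)\,\sigma_d=\sigma_d.$$
Expanding $\prod_{i=2}^{m-1}\big((x_1)+(x_i)\big)$ and using $(x_1)^2=0$ gives $\sigma_d$ as well.

Let $Z\subset\Sigma\times E$ be a smooth subvariety. We denote its points by $(S,a)$, and we write $\alpha_Z\in H^d(\mathbf C(Z))$ for the class $\alpha(S)$ at the generic point.

**Lemma (1.7).** *For every $z\in Z$ the class $\alpha_Z$ comes from a unique class in $H^d(\mathcal O_{Z,z})$. The value of this class at a field-valued point $(S,a)$ centered at $z$ is $\alpha(S)$. In particular $\alpha_Z\neq0$ as soon as $\alpha(S)\ne0$ at one field-valued point of $Z$.*

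**Proof.** Over the local ring $\mathcal O_{Z,z}$ the matrix $S$ has a diagonalization with unit entries. The formula in (1.5) then defines the required class. Uniqueness and the last assertion follow from the injectivity in H3).

## 2. Quadratic forms which escape to infinity.

By a *valued field* we mean a field which is complete for a discrete valuation trivial on $\mathbf C$. A vector or matrix over such a field is *integral* if its coordinates lie in the valuation ring.

**Definition (2.1).** A closed subset $Z\subset\Sigma\times E$ is *bounded* if, for every valued field $F$, each point $(S,a)\in Z(F)$ with $\alpha(S)\ne0$ is integral.

The condition $\alpha(S)\neq0$ plays the role that definiteness plays over the real numbers.

For $K\subset[m]$ let $e_K$ be the corresponding basis vector of $\wedge^{|K|}E$, and let $K'$ be the complement of $K$. A matrix $S$ defines a quadratic form on $\wedge^kE$ by
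$$\wedge^kS(\phi,\phi)=\sum_{|I|=|J|=k}\det(S_{I,J})\,\phi_I\phi_J.$$
For $\phi\in\wedge^kE$ and $\psi\in\wedge^{m-k}E$ we put
$$p_{\phi,\psi}(S)=\wedge^kS(\phi,\phi)+\wedge^{m-k}S(\psi,\psi).$$
Note that $p_{\phi,\psi}$ is a linear combination of minors of $S$.

**Proposition (2.2).** *Let $F$ be a valued field and let $S\in\Sigma(F)$ satisfy $\alpha(S)\ne0$. Then $S=h^th$ for some $h\in SL(m,F_1)$, where $F_1$ is a finite extension of $F$, and $h$ can be chosen with the following property.*

*Let $k<m/2$ be odd, let $\phi\in\wedge^kE$ and $\psi\in\wedge^{m-k}E$, and let $a\in F^m$, with $a=0$ if $k=1$. If $S(a,a)+p_{\phi,\psi}(S)$ is integral, then $ha$, $h\phi$ and $h\psi$ are integral.*

**Proof.** Write $S=g^tDg$ with $g\in SL(m,F)$ and $D=\mathrm{diag}(x_1,\dots,x_m)$, so that $x_1\cdots x_m=1$. Choose square roots $\xi_i$ of the $x_i$ with $\xi_1\cdots\xi_m=1$, and put $h=\mathrm{diag}(\xi_1,\dots,\xi_m)\,g$. We write $x_K$ and $\xi_K$ for the products over $K\subset[m]$.

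We first show that the diagonal form $\theta$ with entries $x_K$, for $|K|\in\{1,k\}$, is anisotropic. By (1.6) and H1), the form
$$\pi=\bigotimes_{i=2}^{m-1}\langle1,x_1x_i\rangle$$
is anisotropic. Up to squares, the entries of $x_1\pi$ are the $x_K$ for $K$ an odd subset of $[m-1]$, each $K$ occurring once.

If $K$ is odd and contains $m$, then $x_K=x_{K'}^{-1}$, and $K'$ is an odd subset of $[m-1]$ because $m$ is even. If moreover $|K|\in\{1,k\}$, then $|K'|>m/2>k$. So the entries of $\theta$ correspond to distinct entries of $x_1\pi$. Thus $\theta$ is a subform of $x_1\pi$, and it is anisotropic.

It follows that if a value $y=\sum y_j$ of $\theta$, written as the sum of its diagonal terms, is integral, then each term $y_j$ is integral. Otherwise let $y_1$ be a term of least valuation. Then $y/y_1$ lies in the maximal ideal, so $1-y/y_1=u^2$ by Hensel's lemma. The relation $u^2y_1+\sum_{j\ne1}y_j=0$ would be a nontrivial zero of $\theta$.

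Now define signs $\varepsilon_K$ by $e_K\wedge e_{K'}=\varepsilon_Ke_{[m]}$. For $|K|=k$ put
$$z_K^{\pm}=(g\phi)_K\pm\varepsilon_K\,x_K^{-1}(g\psi)_{K'}\in F.$$
By the Cauchy-Binet formula,
$$p_{\phi,\psi}(S)=\sum_{|K|=k}\Big(x_K\,(g\phi)_K^2+x_K^{-1}(g\psi)_{K'}^2\Big).$$
Since $\det g=1$, the sum $\gamma=\sum_K\varepsilon_K(g\phi)_K(g\psi)_{K'}$ is the coefficient of $\phi\wedge\psi$, which is a complex number. Therefore
$$\sum_i x_i(ga)_i^2+\sum_{|K|=k}x_K(z_K^\pm)^2=S(a,a)+p_{\phi,\psi}(S)\pm2\gamma .$$

For either sign, the left side is a value of $\theta$ and the right side is integral. Hence all the terms on the left are integral, and so are their square roots
$$\xi_i(ga)_i=(ha)_i,\qquad \xi_Kz_K^\pm=(h\phi)_K\pm\varepsilon_K(h\psi)_{K'}.$$
Adding and subtracting the last two expressions concludes the proof.

To deduce that $h$ itself is integral we need a stable vector. The lemma below is an instance of the Hilbert-Mumford criterion [M-F-K], and we include a direct proof.

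**Lemma (2.3).** *Let $m\ge8$. There is a pair $v=(\phi,\psi)\in\wedge^3E\oplus\wedge^{m-3}E$ with rational coordinates such that, for every valued field $F$ and every $h\in SL(m,F)$, if $hv$ is integral then $h$ is integral.*

**Proof.** Put $G=SL(m)$ and $V=\wedge^3E\oplus\wedge^{m-3}E$. Let $\lambda=(\lambda_1,\dots,\lambda_m)$, with $\sum\lambda_i=0$, be a nonzero diagonal one-parameter subgroup. Let $V_\lambda\subset V$ be the sum of its weight spaces of weight $\ge0$.

The space $V_\lambda$ is stable under a parabolic subgroup of codimension $\mu$, where $\mu>0$ is the number of pairs $\{i,j\}$ with $\lambda_i\ne\lambda_j$. So $G\cdot V_\lambda$ is closed, of dimension at most $\mu+\dim V_\lambda$. The weights of $V$ are the numbers $\pm\lambda_K$, where $\lambda_K=\sum_{i\in K}\lambda_i$ and $|K|=3$. So $V_\lambda$ has codimension $\nu$, the number of triples of nonzero weight.

We claim that $\nu>\mu$. Call two triples adjacent if they have two elements in common. Each triple has $3(m-3)$ neighbours. There are $\mu\binom{m-2}2$ pairs of adjacent triples with different weights, and each such pair contains a triple of nonzero weight. Hence
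$$3(m-3)\,\nu\ \ge\ \mu\binom{m-2}{2},\qquad\text{that is,}\qquad \nu\ge\frac{m-2}6\,\mu\ge\mu .$$

If $\nu=\mu$, the count is an equality, and so no two adjacent triples both have nonzero weight. Take $K$ with $\lambda_K\neq0$. Then $\lambda_j=\lambda_i-\lambda_K$ for all $i\in K$ and $j\notin K$. Thus $\lambda$ takes a constant value $b\ne0$ on $K$ and the value $-2b$ outside $K$. This gives $\sum\lambda_i=(9-2m)b\ne0$, a contradiction. The claim is proved.

There are finitely many subspaces $V_\lambda$, and by the claim no $G\cdot V_\lambda$ equals $V$. So we can choose $v$ with rational coordinates outside all of them.

Suppose that $hv$ is integral and $h$ is not. By the Smith normal form, $h=g_1\lambda(t)g_2$, where $t$ is a uniformizer, $g_1$ and $g_2$ are integral of determinant one, and $\lambda\ne0$. Since $\lambda(t)g_2v$ is integral, the components of $g_2v$ of negative weight vanish modulo $t$. Reducing modulo $t$, we find that $v$ lies in the closed set $G\cdot V_\lambda$, against its choice.

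For $m\ge8$ we fix such a pair and write $p=p_{\phi,\psi}$.

**Corollary (2.4).** *Let $m\ge8$, $s\in\mathbf C^*$ and $\kappa\in\mathbf C$. The hypersurface $S(a,a)+s\,p(S)=\kappa$ in $\Sigma\times E$ is bounded.*

**Proof.** Let $(S,a)$ be a point over a valued field with $\alpha(S)\ne0$. Apply (2.2) with $k=3$ to the pair $(\sqrt s\,\phi,\sqrt s\,\psi)$. Then $ha$, $h\phi$ and $h\psi$ are integral. By (2.3) the matrix $h$ is integral, and so is $h^{-1}$. Hence $S=h^th$ and $a=h^{-1}(ha)$ are integral.

## 3. An obstruction.

We first turn boundedness into a statement on zero-cycles.

**Proposition (3.1).** *Let $Z\subset\Sigma\times E$ be a smooth closed bounded subvariety with $\alpha_Z\ne0$. Then $Z$ does not have property (D).*

**Proof.** Let $Y$ be a smooth projective compactification of $Z$. We begin with an observation. Let $F$ be a valued field, and suppose that a point $(S,a)\in Z(F)$ specializes to a point of $Y\setminus Z$. Then it is not integral, because $Z$ is closed in the affine space of pairs $(S,a)$. By boundedness, $\alpha(S)=0$.

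The class $\alpha_Z$ has zero residue along the prime divisors which meet $Z$, by (1.7). Along a prime divisor in $Y\setminus Z$ it vanishes over the completion, by the observation, so its residue is zero there too. Thus H4) applies to $\alpha_Z$.

We claim that $\alpha_Z(y)=0$ for every field $L$ and every $y\in(Y\setminus Z)(L)$. Since $Y$ is smooth, there is an arc $\mathrm{Spec}\,L[[t]]\to Y$ through $y$ whose generic point maps to $Z$. Pull back along this arc the class in $H^d(\mathcal O_{Y,y})$ given by H3). Its restriction to $L((t))$ is zero, by (1.7) and the observation. By H2) its value $\alpha_Z(y)$ at the closed point is zero as well.

Now put $K=\mathbf C(Z)$ and assume that $Z$ has property (D). By the localization sequence,
$$\delta_Y=z_K+z'+2z''\quad\text{in } CH_0(Y_K),$$
with $z\in CH_0(Y)$ and $z'$ supported on $(Y\setminus Z)_K$. Apply the homomorphism of H4). The left side gives $\alpha_Z$. On the right, $z_K$ gives zero since $H^d(\mathbf C)=0$, the cycle $z'$ gives zero by the claim, and $2z''$ gives zero since $H^d(K)$ is $2$-torsion. So $\alpha_Z=0$, a contradiction.

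Boundedness will come from adding a perturbation to simple equations. The next proposition shows that the nonvanishing of $\alpha$ can be checked before perturbing.

**Proposition (3.2).** *Let $A$ be either $E$ or a point of $E$ with rational coordinates. Let $u_1,\dots,u_r,p_1,\dots,p_r$ be polynomial functions on $\Sigma\times A$ with rational coefficients. For $s\in\mathbf C$ and $\kappa\in\mathbf C^r$, let $Z_{s,\kappa}\subset\Sigma\times A$ be the subscheme*
$$u_j+s\,p_j=\kappa_j,\qquad j=1,\dots,r.$$
*Assume the following.*

*a) $Z_{s,\kappa}$ is bounded whenever $s\neq0$.*

*b) For every $\kappa\in(\mathbf C^*)^r$, the scheme $Z_{0,\kappa}$ has a point $(S_0,a_0)$ over some field $L$ at which $du_1,\dots,du_r$ are independent and $\alpha(S_0)\neq0$.*

*Then for some $(s,\kappa)$ the scheme $Z_{s,\kappa}$ is smooth of pure codimension $r$ in $\Sigma\times A$, and one of its components does not have property (D).*

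**Proof.** Choose $\kappa_1,\dots,\kappa_r\in\mathbf C$ algebraically independent over $\mathbf Q$. Let $s$ be the variable of $\Omega$, and let $Z'$ be the $\Omega$-scheme defined by the equations above. The map $(u_j+sp_j)_j$ is defined over $\mathbf Q(s)$, and the $\kappa_j$ are algebraically independent over this field. By generic smoothness, $\kappa$ is a regular value of the map. So $Z'$ is smooth of pure codimension $r$.

By Hensel's lemma the point in b) lifts to a solution $(S,a)$ over $L[[s]]$. Diagonalizing $S$ over $L[[s]]$, we see that $\alpha(S)$ is the image of $\alpha(S_0)$. By H2) it is nonzero over each field $L((s^{1/e}))$. Hence it is nonzero over their union, which is a field containing $\Omega$. So $Z'$ has a field-valued point at which $\alpha\neq0$.

The functions $u_j$ and $p_j$ have rational coefficients. So an isomorphism $\Omega\simeq\mathbf C$ carries $Z'$ to a scheme $Z_{s',\kappa'}$ with $s'\ne0$. Let $Z$ be its component containing the point just found. It is bounded by a), and $\alpha_Z\ne0$ by (1.7). We conclude by (3.1).

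Finally we pass from a special affine section to the very general projective one.

**Lemma (3.3).** *Let $0<c<\dim LG$, and let $f_1,\dots,f_c$ be linear combinations of minors of $T$. Assume that their zero scheme in $\mathbf A$ is smooth of pure codimension $c$, and that one of its components $Z$ does not have property (D). Then a very general linear section $X\subset LG$ of codimension $c$ does not have property (D).*

**Proof.** Choose combinations of minors $f'_1,\dots,f'_c$ whose coefficients are algebraically independent over the field generated by the coefficients of the $f_i$. Consider the subscheme of $\mathbf A_{\mathbf C[[s]]}$ defined by the equations $f_i+sf_i'=0$. Remove from it the components of the special fiber other than $Z$, and call the result $\mathcal W$.

The coefficients of the $f_i+sf'_i$ are algebraically independent over $\mathbf Q$. So a suitable isomorphism $\mathbf C\simeq\Omega$ carries $X\cap\mathbf A$ to $\mathcal W_\Omega$, which is therefore a smooth variety. By the Jacobian criterion, $\mathcal W$ is also smooth over $\mathbf C[[s]]$ along $Z$.

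If $X$ had property (D), then so would $\mathcal W_\Omega$ by (1.3), and hence $Z$ by (1.4).

## 4. Linear sections of $LG(n,2n)$ for $n\geq 8$.

We can now prove the result announced at the beginning.

**Theorem (4.1).** *Let $n\ge8$, and let $X\subset LG(n,2n)$ be a very general linear section of codimension $c$ and of positive dimension.*

*1) If $c\le1$, then $X$ is rational.*

*2) If $c\ge3$, or if $c=2$ and $n$ is even, then $X$ is not retract rational, and in particular it is not stably rational. Moreover, every dominant generically finite rational map from a projective space to $X$ has even degree.*

**Proof.** We dispose first of the extreme values of $c$, and then treat the two parities of $n$ separately.

*1st Step. The cases $c\le1$ and $c>n$.* For $c=0$ the variety $X$ contains $\mathbf A$. For $c=1$, note that every minor has degree at most one in the entry $T_{nn}$. So the equation of $X\cap\mathbf A$ is $T_{nn}\,g+g'=0$, where $g\ne0$ and $g'$ depend only on the other entries. Solving for $T_{nn}$ shows that $X$ is rational.

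For $c>n$ the bundle $K_X=\mathcal O_X(c-n-1)$ has a nonzero section. So $X$ is not unirational, and 2) holds.

In the remaining cases it suffices, by (1.3), to show that $X$ does not have property (D).

*2nd Step. Let $n$ be even and $2\le c\le n$.* Put $m=n$ and $r=c-1$, so that $1\le r\le m-1$. We apply (3.2) with $A=\{e_1\}$ and
$$u_j=S_{1j}\quad(1\le j\le r),\qquad p_1=p,\qquad p_2=\dots=p_r=0 .$$
Since $S_{11}=S(e_1,e_1)$, condition a) follows from (2.4).

For b) take $L=\mathbf C(y_2,\dots,y_{m-1})$ and $S_0=g^tDg$, where
$$D=\mathrm{diag}\big(\kappa_1,\ y_2,\dots,y_{m-1},\ (\kappa_1y_2\cdots y_{m-1})^{-1}\big)$$
and $g$ is the identity matrix with its first row replaced by
$$(1,\ \kappa_2/\kappa_1,\dots,\kappa_r/\kappa_1,\ 0,\dots,0).$$
Then $\det S_0=1$ and $(S_0)_{1j}=\kappa_j$ for $j\le r$. By (1.6) and H2),
$$\alpha(S_0)=(y_2)\cdots(y_{m-1})\ne0 .$$
The cofactor of the entry $S_{mm}$ at $S_0$ is $\kappa_1y_2\cdots y_{m-1}\ne0$. So the entries $S_{ij}$ with $i\le j$, other than $S_{mm}$, are local coordinates on $\Sigma$ at $S_0$. In particular the $du_j$ are independent there, and b) holds.

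Now identify $T$ with $S$. The scheme $Z_{s,\kappa}$ provided by (3.2) is cut out in $\mathbf A$ by the $c$ equations
$$\det S=1,\qquad S_{11}+s\,p(S)=\kappa_1,\qquad S_{1j}=\kappa_j\quad(2\le j\le r).$$
All of them are linear in the minors of $T$, so (3.3) applies.

*3rd Step. Let $n$ be odd and $3\le c\le n$.* Put $m=n-1\ge8$ and $r=c-2$, so that again $1\le r\le m-1$. This time we apply (3.2) with $A=E$ and
$$u_1=S(a,a),\qquad u_j=S_{1j}\quad(2\le j\le r),\qquad p_1=p,\qquad p_2=\dots=p_r=0.$$
Condition a) is again (2.4). For b) take the point $(S_0,e_1)$, with $S_0$ as in the previous step. The $du_j$ are independent there, since they are already independent on $\Sigma\times\{e_1\}$.

Write
$$T=\begin{pmatrix}S&b\\ b^t&\tau\end{pmatrix}.$$
The two equations $\tau=0$ and $\det S=1$ define a smooth subvariety of codimension two in $\mathbf A$. The substitution $b=Sa$ identifies it with $\Sigma\times E$. On this subvariety
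$$-\det T=b^tS^{-1}b=S(a,a).$$
So $Z_{s,\kappa}$ is cut out in $\mathbf A$ by the $c$ equations
$$\tau=0,\quad\det S=1,\quad-\det T+s\,p(S)=\kappa_1,\quad S_{1j}=\kappa_j\quad(2\le j\le r).$$
They are linear in the minors of $T$, and (3.3) concludes the proof.

**Remark (4.2).** The first case of the theorem is a Fano manifold of dimension 34 and index 7, cut out in $LG(8,16)$ by two hyperplanes. For every even $n\ge8$ we obtain a stably irrational Fano manifold of index $n-1$ which is a hyperplane section of a rational one.

## 5. Sections of index one in $LG(4,8)$ and $LG(6,12)$.

Lemma (2.3) needs $m\ge8$. When more hyperplanes are available, we can replace the pair $(\phi,\psi)$ by several pairs consisting of a vector and a covector. This reaches two smaller cases.

**Theorem (5.1).** *Let $n=4$ or $n=6$, and let $X\subset LG(n,2n)$ be a very general linear section of codimension $n$. It is a Fano manifold of index one, of dimension $6$ or $15$ respectively. Then $X$ is not retract rational, and in particular it is not stably rational.*

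**Proof.** Put $m=n$ and $r=m-1$, and let $\psi_i=e_{[m]\setminus\{i\}}\in\wedge^{m-1}E$. We apply (3.2) with $A=\{0\}$ and
$$u_i=S_{ii},\qquad p_i=\wedge^{m-1}S(\psi_i,\psi_i),\qquad i=1,\dots,m-1 .$$

To check a), let $s\neq0$ and let $S$ be a point of $Z_{s,\kappa}$ over a valued field with $\alpha(S)\ne0$. We have $u_i+sp_i=p_{e_i,\sqrt s\,\psi_i}$. So (2.2), with $k=1$, shows that $he_i$ and $h\psi_i$ are integral for all $i\le m-1$. Then $h\psi_m=he_1\wedge\dots\wedge he_{m-1}$ is integral too.

Hence all the cofactors of $h$ are integral. Since $\det h=1$, this means that $h^{-1}$ is integral, and therefore so are $h$ and $S=h^th$.

To check b), take $L=\mathbf C(y_2,\dots,y_{m-1})$ and put
$$x_1=\kappa_1,\qquad x_i=\kappa_i-\kappa_1y_i^2\quad(2\le i\le m-1),\qquad x_m=(x_1\cdots x_{m-1})^{-1}.$$
Let $S_0=g^t\,\mathrm{diag}(x_1,\dots,x_m)\,g$, where $g$ is the identity matrix with its first row replaced by $(1,y_2,\dots,y_{m-1},0)$. Then $\det S_0=1$ and $(S_0)_{ii}=\kappa_i$ for $i\le m-1$.

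The cofactor of $S_{mm}$ is $x_1\cdots x_{m-1}\ne0$, so the $du_i$ are independent at $S_0$. Each $x_i$ with $2\le i\le m-1$ has a simple root as a polynomial in $y_i$. By (1.6) and H2),
$$\alpha(S_0)=(x_2)\cdots(x_{m-1})\neq0.$$

The $n$ equations $\det S=1$ and $u_i+sp_i=\kappa_i$ are linear in the minors of $T=S$. The theorem follows from (3.3) and (1.3).

**Remark (5.2).** Both (1.6) and (2.2) use that $m$ is even. For odd $n$ we spent one hyperplane to reduce to matrices of even size, and this is why $c=2$ is missing there. That case remains open, as do the cases $4\le n\le7$, $2\le c\le n$ other than the two above.
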